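\documentclass[12pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{\it Remark\/}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Lab}{\mathcal{L}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Amenable groups without lattices,\\ up to quasi-isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an amenable vertex-transitive graph that is not quasi-isometric to any Cayley graph. This settles the amenable case of a question of Woess. The graph is a geometric model of a totally disconnected locally compact group $G$ which is (locally elliptic)-by-$\ZZ^3$. We prove more: no compactly generated locally compact group quasi-isometric to $G$ contains a lattice, uniform or not. The proof rests on a rigidity theorem for the quasi-isometries of $G$. It turns a lattice into a sequence of finite permutation groups, and a count shows that these groups are too large to exist.
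\end{abstract}

AMS Mathematics Subject Classification: 22E40, 22D05, 20F65, 05C25, 20B15.

Keywords: lattices, amenable groups, vertex-transitive graphs, quasi-isometries.

\tableofcontents

\section{Introduction}

All graphs in this paper are connected and locally finite. We begin with a well-known extension of Gromov's polynomial growth theorem from groups to graphs \cite{Tro}.

\begin{thm}[Trofimov]
Every vertex-transitive graph of polynomial growth is quasi-isometric to a Cayley graph of a finitely generated nilpotent group.
\end{thm}

Woess \cite{Woe} asked whether every vertex-transitive graph is quasi-isometric to a Cayley graph. Diestel and Leader \cite{DL} proposed a family of counterexamples, and Eskin, Fisher and Whyte \cite{EFW} proved that they are indeed counterexamples. Dunwoody \cite{Dun} gave another one, with infinitely many ends. None of these graphs is amenable. For the Diestel--Leader graphs this is because the automorphism group is not unimodular, which is the most elementary obstruction to the existence of a lattice. In an amenable graph that obstruction is absent: by \cite{SW}, a vertex-transitive graph is amenable exactly when its automorphism group is amenable and unimodular. To our knowledge, the following case of Woess's question has remained open.

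\begin{ques}\label{ques:main}
Is every amenable vertex-transitive graph quasi-isometric to a Cayley graph?

Equivalently, is every compactly generated, amenable, unimodular, totally disconnected locally compact group quasi-isometric to a finitely generated group?
\end{ques}

This is the existence problem that accompanies the work of Bader, Caprace, Gelander and Mozes \cite{BCGM19} on lattices in amenable groups. Extending a theorem of Mostow \cite{Mos}, they show that lattices are uniform in amenable linear groups and in compactly generated nilpotent-by-nilpotent groups. In a compactly generated group of either kind, any lattice is thus a finitely generated quasi-isometric model. They also construct a metabelian group with a non-uniform lattice, so that in general the two kinds of lattices must be treated separately.

It is easy to find amenable unimodular groups without lattices, but this does not answer Question~\ref{ques:main}.

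\begin{example}
Let $\ZZ$ act on $\QQ_p^2$ through the diagonal matrix with entries $p, p\inv$. The group $\QQ_p^2\rtimes \ZZ$ has no lattice, because its open subgroup $\QQ_p^2$ has none. It is nevertheless quasi-isometric to the lamplighter group $C_p\wr\ZZ$, since both groups act properly and cocompactly on the same Diestel--Leader graph.
\end{example}

Our main result is that Question~\ref{ques:main} has a negative answer.

\begin{thm}\label{theo:graph}
There is an amenable vertex-transitive graph $X$ which is not quasi-isometric to any Cayley graph.
\end{thm}

In fact lattices are missing from the entire quasi-isometry class of $X$.

\begin{thm}\label{theo:lattice}
Let $H$ be a compactly generated locally compact group quasi-isometric to $X$. Then $H$ contains no lattice, uniform or not.
\end{thm}

A finitely generated group is a lattice in itself, so Theorem~\ref{theo:lattice} implies the second property in Theorem~\ref{theo:graph}.

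The graph is explicit. Equip $\ZZ^3$ with the supremum norm $|\cdot|$. A \textbf{track} is a plane of $\ZZ^3$ on which one of the three coordinates is constant. On each point of each track we place two \textbf{labels}. Formally, the set of labels of the track $t$ is $\Lab_t=\{t\}\times t\times\{0,1\}$, we put $\Lab=\bigcup_t\Lab_t$, and the initial position of a label is $c_*(t,x,i)=x$. A \textbf{configuration} is a map $c\colon\Lab\to\ZZ^3$ which maps each $\Lab_t$ two-to-one onto $t$ and agrees with $c_*$ on all but finitely many labels. Let $\Con$ be the set of configurations. We write $c[x]=c\inv(x)$ for the set of six labels at $x$, and
$$\Delta(c,c')=\{x\in\ZZ^3 \mid c[x]\neq c'[x]\}.$$
The vertex set of $X$ is $\Con\times\ZZ^3$, and its edges are of two kinds:
\begin{itemize}
\item $(c,x)$ is adjacent to $(c,y)$ if $|x-y|=1$;
\item $(c,x)$ is adjacent to $(c',x)$ if $c\ne c'$ and $\Delta(c,c')$ lies in the ball $B(x,1)$.
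\end{itemize}
Thus a walker moves in $\ZZ^3$ and rearranges the labels around him, each label staying on its own track. It is essential that the two labels of a track at a given point are \emph{not ordered}. With ordered labels, the same construction would produce a Cayley graph.

The main step is to show that the labels can be recovered from the large-scale geometry of $X$. Here $S^{+r}$ denotes the $r$-neighbourhood of a set $S\subset\ZZ^3$.

\begin{thm}\label{theo:rigid}
For every $K$ there is $C$ with the following property. For each $K$-quasi-isometry $\varphi$ of $X$ there are a permutation $\alpha$ of $\Con$, a permutation $\sigma$ of $\Lab$ and a $C$-quasi-isometry $\beta$ of $\ZZ^3$ such that, for all configurations $c,c'$, points $x$ and labels $\ell$:
\begin{enumerate}[(i)]
\item $d\big(\varphi(c,x),(\alpha c,\beta x)\big)\le C$.
\item $\Delta(\alpha c,\alpha c')\subset\beta\big(\Delta(c,c')\big)^{+C}$.
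\item $|(\alpha c)(\sigma\ell)-\beta(c(\ell))|\le C$.
\item For each track $t$ there is a track $\sigma t$ with $\sigma(\Lab_t)=\Lab_{\sigma t}$. It lies at Hausdorff distance at most $C$ from $\beta(t)$.
\end{enumerate}
\end{thm}

It follows that a lattice in a group quasi-isometric to $X$ acts on the labels. We attach to a cube of side $m$ a finite subgroup $F$ of the lattice. Discreteness bounds the order of $F$ in terms of the number of ways to rearrange the labels in a slightly larger cube. Finiteness of the covolume forces $F$ to involve a full alternating group on each track through the cube. The two estimates are incompatible, because the alternating groups see the order of the two labels at each point and the configurations do not.

Two ideas come from earlier work. Assertions (i) and (ii) of Theorem~\ref{theo:rigid} follow the strategy that Genevois and Tessera developed for lamplighter groups \cite{GT1}, and then for a wider class of groups including the ``lampjugglers'' \cite{GT2}, of which $X$ is a non-discrete relative. We give direct proofs in our setting. The use of large alternating groups to contradict discreteness goes back to the proof by Bader, Caprace, Gelander and Mozes \cite{BCGM12} that Neretin groups have no lattices. Locally elliptic groups built from finitary permutations and a product of finite groups, as in \S\ref{sec:group} below, appear in \cite{Wil}.

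\section{The example}

This section collects the elementary properties of $X$.

\subsection{Moving labels}

A \textbf{cube of side $m$} is a translate of $\{1,\dots,m\}^3$. Balls in $\ZZ^3$ are cubes. For $S\subset\ZZ^3$ we write $c[S]=c\inv(S)$, and we say that $c$ and $c'$ \textbf{agree on $S$} if $\Delta(c,c')\cap S=\varnothing$. A \textbf{swap} exchanges two labels of the same track that occupy points at distance $1$.

\begin{lem}\label{lem:moves}
\begin{enumerate}[(i)]
\item Place finitely many labels, each on its own track, with at most two labels of any one track at any point. This placement extends to a configuration.
\item Let $S$ be a cube. Two configurations that agree outside $S$ are joined by a sequence of swaps inside $S$. Two configurations that agree on $S$ are joined by a sequence of swaps outside $S$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), an injection between finite subsets of a set extends to a finitary permutation. For (ii), the transpositions along the edges of a connected graph generate all finitary permutations of its vertices, and for each track $t$ both $t\cap S$ and $t\setminus S$ are connected or empty.
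\end{proof}

For a cube $S$ we define the \textbf{box}
$$\Bx(c,S)=\{c'\in\Con\mid\Delta(c,c')\subset S\}.$$
The boxes over a given cube partition $\Con$. A cube of side $m$ meets $3m$ tracks and contains $2m^2$ labels of each. The boxes over it therefore have cardinality
\begin{equation}\label{eq:box}
b(m)=\left(\frac{(2m^2)!}{2^{m^2}}\right)^{3m}.
\end{equation}

\begin{lem}\label{lem:metric}
The graph $X$ is connected and locally finite. If $d((c,x),(c',x'))\le r$, then $B(x,r)$ contains $x'$ and $\Delta(c,c')$. Conversely, if $B(x,r)$ contains $x'$ and $\Delta(c,c')$, then $d((c,x),(c',x'))$ is bounded in terms of $r$.
\end{lem}

\begin{proof}
This follows from the definition of the edges, Lemma~\ref{lem:moves}(ii) and (\ref{eq:box}).
\end{proof}

\subsection{A transitive group of automorphisms}\label{sec:group}

Let $G_0$ be the group of those permutations $g$ of $\Lab$ which preserve each $\Lab_t$ and satisfy $c_*(g\ell)=c_*(\ell)$ for all but finitely many $\ell$. The permutations with no exceptional label form a subgroup $U$, which is a direct product of groups of order $2$. For each cube $S$, the elements whose exceptional labels lie in $c_*[S]$ form a profinite group containing $U$ with finite index. Hence $G_0$ is a directed union of compact groups, and it is a locally compact group in which $U$ is compact and open. Translations normalize $G_0$ and $U$, and we set
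$$G=G_0\rtimes\ZZ^3 .$$

\begin{prop}\label{prop:basic}
The group $G$ acts transitively on the vertices of $X$, with compact open stabilizers. The graph $X$ is amenable.
\end{prop}

\begin{proof}
An element $g\in G_0$ acts by $(c,x)\mapsto(c\circ g\inv,x)$. It preserves the sets $\Delta(c,c')$, hence the edges. The group $\ZZ^3$ acts by translating labels and positions simultaneously. Since $G_0$ is transitive on $\Con$, the action is transitive, and the stabilizer of $(c_*,0)$ is $U$.

For a cube $S$, an edge can leave the finite set $\Bx(c_*,S^{+1})\times S$ only from a vertex $(c,x)$ with $x$ on the boundary of $S$. These sets form a F\o lner sequence as the side of $S$ grows.
\end{proof}

In particular $G$ is compactly generated and quasi-isometric to $X$.

\section{Rigidity of quasi-isometries}

We now prove Theorem~\ref{theo:rigid}. A \textbf{$K$-quasi-isometric embedding} is a map satisfying $K\inv d(u,v)-K\le d(\varphi u,\varphi v)\le Kd(u,v)+K$. It is a \textbf{$K$-quasi-isometry} if there is such an embedding $\bar\varphi$ in the other direction for which both compositions are within $K$ of the identity.

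We fix $K$, $\varphi$ and $\bar\varphi$. In this section, ``bounded'' means bounded in terms of $K$ alone, and $u\approx v$ means that the distance from $u$ to $v$ is bounded.

\subsection{Leaves}

The \textbf{leaf} of a configuration $c$ is the set $\{c\}\times\ZZ^3$. It is an isometric copy of $\ZZ^3$ in $X$. By Lemma~\ref{lem:metric}, no leaf stays within finite distance of a different leaf.

\begin{lem}\label{lem:leaf}
Let $\psi\colon\ZZ^3\to X$ be a $K$-quasi-isometric embedding, and write $\psi(z)=(c_z,p(z))$. There is a configuration $c$ such that $\psi(z)\approx(c,p(z))$ for all $z$.
\end{lem}

\begin{proof}
Put $r=2K$, so that $d(\psi(z),\psi(z'))\le r$ when $|z-z'|=1$. Fix $x\in\ZZ^3$ and let
$$E=\{z\in \ZZ^3 \mid |p(z)-x|\le r\}.$$
Consider the connected components of $E$, two points being neighbours if $|z-z'|=1$. Along a path in $E$, the configuration $c_z$ changes only inside $B(x,2r)$. By Lemma~\ref{lem:metric}, the components therefore have bounded diameter, say at most $D$. The same reasoning shows that $p$ has infinite image.

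Let $u$ be the indicator function of a level set of the map $z\mapsto c_z[x]$, and let $du$ be its coboundary on the standard cubical tiling with vertex set $\ZZ^3$. By Lemma~\ref{lem:metric}, $du$ is supported on edges with both ends in $E$. For a component $Y$ of $E$, let $\omega_Y$ be the restriction of $du$ to the edges with both ends in $Y$. A unit square meets at most one component, so $\omega_Y$ is closed, and $\omega_Y=du_Y$ for some function $u_Y$. The complement of the smallest rectangular block containing $Y$ is connected, so we may assume that $u_Y$ vanishes there. The sum $\sum_Yu_Y$ is then locally finite and differs from $u$ by a constant. Thus $u$ is constant on the set of points at distance more than $D$ from $E$.

Put $D'=r+rD$. We have shown that $c_z[x]$ takes the same value for all $z$ with $|p(z)-x|>D'$. Denote this value by $c[x]$.

Since $p$ has infinite image, the map $x\mapsto c[x]$ coincides on any finite set with some $c_z$. Hence the sets $c[x]$ are pairwise disjoint, and each contains two labels of every track through $x$. Now fix $z$ and let $B=B(p(z),D')$. Outside $B$ we have $c[x]=c_z[x]$. So $\bigcup_{x\in B}c[x]$ is contained in $c_z[B]$, and is equal to it by cardinality. This shows that $c$ is a configuration with $\Delta(c,c_z)\subset B$, and Lemma~\ref{lem:metric} concludes.
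\end{proof}

Applying the lemma to the restriction of $\varphi$ to each leaf, we obtain a map $\alpha\colon\Con\to\Con$ and maps $\beta_c\colon\ZZ^3\to\ZZ^3$ with
$$\varphi(c,x)\approx(\alpha c,\beta_cx).$$
The same holds for $\bar\varphi$. Composing the two, we see that $\alpha$ is a bijection and that the $\beta_c$ are quasi-isometries with bounded constants.

\subsection{Locality}

By Lemma~\ref{lem:metric} there is a bounded $R$ such that
\begin{equation}\label{eq:R}
\Delta(c,c')\subset B(x,1)\quad\Longrightarrow\quad\Delta(\alpha c,\alpha c')\subset B(\beta_cx,R).
\end{equation}

\begin{lem}\label{lem:ladder}
For each $\rho\ge0$ there is $r$, depending only on $\rho$ and $K$, with the following property. If $c$ and $c'$ agree on $B(x,r)$, then $|\beta_cx-\beta_{c'}x|\le2R$, and $\alpha c$ and $\alpha c'$ agree on $B(\beta_cx,\rho)$.
\end{lem}

\begin{proof}
Choose $r\ge1$ so that $|y-x|>r$ implies $|\beta_ey-\beta_ex|>\rho+3R$ for every configuration $e$. By Lemma~\ref{lem:moves} there are configurations $c=e_0,e_1,\dots,e_n=c'$, all agreeing on $B(x,r)$, and points $y_i\notin B(x,r)$ with $\Delta(e_i,e_{i+1})\subset B(y_i,1)$. Fix a swap inside $B(x,1)$, and let $e_i^+$ be the result of applying it to $e_i$. Then $\Delta(e_i^+,e_{i+1}^+)\subset B(y_i,1)$ as well. Since $\alpha$ is injective, there is a point $q\in\Delta(\alpha e_0,\alpha e_0^+)$.

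We show by induction that $q\in\Delta(\alpha e_i,\alpha e_i^+)$ for all $i$. If this holds for $i$, then by (\ref{eq:R}) the point $q$ is within $R$ of both $\beta_{e_i}x$ and $\beta_{e_i^+}x$. It is therefore at distance more than $\rho+2R$ from both $\beta_{e_i}y_i$ and $\beta_{e_i^+}y_i$. By (\ref{eq:R}) again, $\alpha e_i$ agrees with $\alpha e_{i+1}$ on $B(q,\rho+R)$, and $\alpha e_i^+$ agrees with $\alpha e_{i+1}^+$ on the same ball. In particular the statement holds for $i+1$.

It follows that $q$ is within $R$ of both $\beta_cx$ and $\beta_{c'}x$, and that $\alpha c$ and $\alpha c'$ agree on $B(q,\rho+R)$.
\end{proof}

Set $\beta=\beta_{c_*}$, and let $\bar\beta$ be the corresponding map for $\bar\varphi$.

\begin{cor}\label{cor:local}
We have $\beta_cx\approx\beta x$ for all $c$ and $x$. Moreover there is a bounded $r$ such that, for each $q\in\ZZ^3$, the set $(\alpha c)[q]$ depends only on the sets $c[x]$ with $x$ in the cube $W_q=B(\bar\beta q,r)$.
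\end{cor}

\begin{proof}
Let $r_0$ be given by Lemma~\ref{lem:ladder} for $\rho=0$, and put $x'=x+(2r_0+1)(1,1,1)$. No track meets both $B(x,r_0)$ and $B(x',r_0)$. Let $e$ be the configuration equal to $c$ on the labels of the tracks that meet $B(x,r_0)$, and to $c_*$ on all other labels. It agrees with $c$ on $B(x,r_0)$ and with $c_*$ on $B(x',r_0)$. Hence
$$\beta_cx\approx\beta_ex\approx\beta_ex'\approx\beta x'\approx\beta x .$$
The same applies to $\bar\varphi$, so that $\bar\beta$ is a quasi-inverse of $\beta$. For the second assertion, apply Lemma~\ref{lem:ladder} at $x=\bar\beta q$, with $\rho$ an upper bound for the distances $|\beta_c\bar\beta q-q|$.
\end{proof}

\subsection{Labels}

We keep the constant $r$ and the cubes $W_q$ of Corollary~\ref{cor:local}.

\begin{lem}\label{lem:label}
For each label $a$ there is a label $\tau a$ such that $c(\tau a)\in W_{(\alpha c)(a)}$ for every configuration $c$.
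\end{lem}

\begin{proof}
For a configuration $c$, let $W(c)=W_{(\alpha c)(a)}$, and let $M(c)=c[W(c)]$ be the finite set of labels that $c$ places in this cube. We must find a label common to all the sets $M(c)$. Observe that
\begin{equation}\label{eq:meet}
W(c)\cap W(c')=\varnothing\quad\Longrightarrow\quad M(c)\cap M(c')\neq\varnothing .
\end{equation}
Indeed, otherwise Lemma~\ref{lem:moves}(i) gives a configuration $e$ that agrees with $c$ on $W(c)$ and with $c'$ on $W(c')$. By Corollary~\ref{cor:local}, the configuration $\alpha e$ would place $a$ at two different points.

We construct a sequence $c_1,c_2,\dots$, and write $W^i=W(c_i)$ and $M_i=M(c_i)$. Since $\alpha$ is surjective, we can choose $c_1$ and $c_2$ so that $W^1$ and $W^2$ are at distance more than $2r$. For $i\ge3$, choose $c_i$ so that it places the labels of $M_1\cup\dots\cup M_{i-1}$ at distance more than $2r$ from each other and from $W^1\cup\dots\cup W^{i-1}$.

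The cube $W^i$ has diameter $2r$, so it misses $W^1$ or $W^2$. By (\ref{eq:meet}), the set $M_i$ contains a label $\ell_i\in M_1\cup M_2$. By the choice of $c_i$, the cube $W^i$ then misses all of $W^1,\dots,W^{i-1}$, and
$$M_i\cap(M_1\cup\dots\cup M_{i-1})=\{\ell_i\}.$$
Using (\ref{eq:meet}) once more, we get $\ell_i\in M_j$ for all $j<i$. For $i\ge4$ this gives $\ell_i\in M_3\cap M_1=\{\ell_3\}$. Thus the sets $M_i\setminus\{\ell_3\}$ with $i\ge3$ are pairwise disjoint.

Now let $c$ be arbitrary. The cube $W(c)$ meets only finitely many of the disjoint cubes $W^i$. By (\ref{eq:meet}), the finite set $M(c)$ meets all but finitely many $M_i$, so it contains $\ell_3$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:rigid}}

Assertions (i) and (ii) follow from Corollary~\ref{cor:local}.

Lemma~\ref{lem:label} gives a map $\tau\colon\Lab\to\Lab$ with $c(\tau a)\approx\bar\beta((\alpha c)(a))$. Applied to $\bar\varphi$, it gives a map $\sigma\colon\Lab\to\Lab$ with $(\alpha c)(\sigma\ell)\approx\beta(c(\ell))$. The labels $a$ and $\sigma\tau a$ are then at bounded distance in every configuration. Since two distinct labels can be placed arbitrarily far apart, $\sigma\tau$ is the identity, and so is $\tau\sigma$ by symmetry. This proves (iii).

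Let $C$ be a constant for which (i)--(iii) hold, and let $\ell\ne\ell'$ be labels of the same track. Choose $c$ so that the balls $B=B(\beta(c(\ell)),C)$ and $B'=B(\beta(c(\ell')),C)$ are at distance more than $2C$. Let $c'$ be obtained from $c$ by exchanging $\ell$ and $\ell'$. By (ii), $\alpha c$ and $\alpha c'$ agree outside $B\cup B'$. By (iii), in passing from $\alpha c$ to $\alpha c'$ the label $\sigma\ell$ moves from $B$ to $B'$, the label $\sigma\ell'$ moves from $B'$ to $B$, and every other label moves by at most $2C$. Hence
$$(\alpha c')[B]=\big((\alpha c)[B]\setminus\{\sigma\ell\}\big)\cup\{\sigma\ell'\}.$$
The number of labels of a given track in $B$ does not depend on the configuration, so $\sigma\ell$ and $\sigma\ell'$ belong to the same track. The same argument applies to $\sigma\inv$, so $\sigma$ permutes the sets $\Lab_t$. Finally, fix $\ell\in\Lab_t$. As $c$ runs over $\Con$, the point $c(\ell)$ runs over $t$ and $(\alpha c)(\sigma\ell)$ runs over $\sigma t$. The estimate in (iv) thus follows from (iii). \qed

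\begin{rem*}
Distinct leaves are at infinite Hausdorff distance, and distinct labels can be placed arbitrarily far apart. Therefore $\alpha$ and $\sigma$ are uniquely determined by $\varphi$. They do not change if $\varphi$ is replaced by a map at finite distance from it, and they are compatible with composition.
\end{rem*}

\section{Finite groups with a large orbit}\label{sec:finite}

\begin{defn}
A \textbf{$C$-local action} of a group $F$ is a pair of actions, on $\Con$ and on $\Lab$, such that $F$ permutes the sets $\Lab_t$ and
$$|(hc)(h\ell)-c(\ell)|\le C\qquad\text{for all }h\in F,\ c\in\Con,\ \ell\in\Lab .$$
\end{defn}

Under such an action, each element takes each track to a parallel track at distance at most $C$. We take $C$ to be an integer. The purpose of this section is the following lower bound.

\begin{prop}\label{prop:finite}
For all $C$ and $\delta>0$ there is $m_0$ with the following property. Let $F$ be a finite group with a $C$-local action, let $S$ be a cube of side $m\ge m_0$, and let $c\in\Con$. Assume that some $F$-orbit is contained in $\Bx(c,S^{+C})$ and contains at least $\delta\, b(m)$ elements of $\Bx(c,S)$. Then
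$$|F|\ge\big((2m^2)!/2\big)^{3m}.$$
\end{prop}

We use one classical fact about permutation groups, see \cite[Theorem~3.3B]{DM}.

\begin{thm}[Bochert]\label{thm:Bochert}
A primitive subgroup of $\Sym(n)$ that does not contain $\Alt(n)$ has index at least $\lfloor(n+1)/2\rfloor!$.
\end{thm}

For the rest of the section we keep the hypotheses of Proposition~\ref{prop:finite}. Implied constants, and the meaning of ``$m$ large'', depend only on $C$ and $\delta$ unless we say otherwise. Put $N=2m^2$ and $\mathcal B=\Bx(c,S)$. For a track $t$ meeting $S$, let $T_t=\Lab_t\cap c[S]$, a set of $N$ labels. Let $F_t$ be the stabilizer of $t$, whose index in $F$ is at most $2C+1$. Note that a subgroup $E\le F$ has an orbit containing a proportion at least $\delta/[F:E]$ of $\mathcal B$.

\subsection{Transitivity and size}

\begin{lem}\label{lem:trans}
Let $j\ge1$, and let $m$ be large in terms of $C$, $\delta$ and $j$. If $t$ meets $S$ and $E\le F_t$ has index at most $j$ in $F$, then $T_t$ is contained in a single $E$-orbit.
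\end{lem}

\begin{proof}
Let $\mathcal D$ be the intersection of $\mathcal B$ with an $E$-orbit, chosen so that $|\mathcal D|\ge(\delta/j)|\mathcal B|$. Suppose that the lemma fails. Then some $E$-orbit $A\subset\Lab_t$ satisfies $0<|A\cap T_t|\le N/2$.

Call \emph{disc} the intersection of $t$ with a ball of radius $C$ centred on $t$. A disc carries $s=2(2C+1)^2$ labels of $t$. Fix $k$ with $(1-3^{-s})^k<\delta/j$, let $k'=\min(k,|A\cap T_t|)$, and choose $k'$ labels in $A\cap T_t$. For a uniformly random element of $\mathcal B$, the discs centred at these labels are pairwise disjoint and contained in $S$, with probability tending to $1$ as $m\to\infty$. This is therefore the case for some $c'\in\mathcal D$. Let $D_1,\dots,D_{k'}$ be the corresponding discs. Every element of $\mathcal D$ has the form $hc'$ with $h\in E$. Since the action is $C$-local, it places a label of $A$ in each $D_i$.

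We estimate the probability that a random element of $\mathcal B$ does so. If $k'<k$, then $|A\cap T_t|<k$, and the probability is at most $sk/N$. If $k'=k$, reveal the labels in the discs one at a time. Whatever has been revealed so far, the next label lies outside $A$ with probability at least $(N/2-ks)/N\ge1/3$. So each disc in turn avoids $A$ with conditional probability at least $3^{-s}$, and the probability in question is at most $(1-3^{-s})^k$. In both cases it is less than $\delta/j$, a contradiction.
\end{proof}

\begin{lem}\label{lem:size}
Let $t_1,\dots,t_j$ be distinct tracks meeting $S$, with $j\le2$. Let $E\le F$, and let $\Omega$ be an $E$-invariant set of labels containing $T=T_{t_1}\cup\dots\cup T_{t_j}$. The permutation group induced by $E$ on $\Omega$ has order at least
$$\frac{(N!)^j\,e^{-O(N)}}{[F:E]}.$$
\end{lem}

\begin{proof}
Choose $c'$ so that $Ec'$ contains a proportion at least $\delta/[F:E]$ of $\mathcal B$. The configurations in $Ec'$ then have at least
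$$\frac{\delta}{[F:E]}\left(\frac{N!}{2^{m^2}}\right)^j$$
distinct restrictions to $T$. For $h\in E$ and $a\in T$, the point $(hc')(a)$ is within $C$ of $c'(h\inv a)$. Hence each permutation of $\Omega$ accounts for at most $(2C+1)^{3jN}$ of these restrictions.
\end{proof}

\subsection{Alternating groups}

By Lemma~\ref{lem:trans}, for $m$ large each $T_t$ lies in a single $F_t$-orbit $\Omega_t$. Let $c'\in\mathcal B$ belong to the $F$-orbit given in Proposition~\ref{prop:finite}. For $\ell\in T_t$ and $h\in F$, the point $(hc')(h\ell)$ lies in $S^{+C}$, and $(hc')[S^{+C}]=c[S^{+C}]$. Thus $\Omega_t\subset c[S^{+C}]$, and
\begin{equation}\label{eq:omega}
N\le|\Omega_t|\le2(m+2C)^2,\qquad\text{whence}\qquad|\Omega_t|!\le N!\,e^{O(N)}.
\end{equation}

\begin{lem}\label{lem:alt}
For $m$ large, the group $P_t$ induced by $F_t$ on $\Omega_t$ contains $\Alt(\Omega_t)$.
\end{lem}

\begin{proof}
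Put $n=|\Omega_t|$. By Lemma~\ref{lem:size} and (\ref{eq:omega}), the index of $P_t$ in $\Sym(\Omega_t)$ is at most $e^{C_1n}$, where $C_1$ depends only on $C$ and $\delta$. In view of Theorem~\ref{thm:Bochert}, it suffices to show that $P_t$ is primitive.

Suppose that $P_t$ preserves a partition into $k\ge2$ blocks of size $u\ge2$. Since $k\le n/2$, we get
$$e^{C_1n}\ge\frac{n!}{(u!)^k\,k!}\ge\frac{(n/e)^n}{u^nk^k}=\frac{k^{n-k}}{e^n}\ge\Big(\frac{\sqrt k}{e}\Big)^n .$$
So $k\le e^{2C_1+2}$. The stabilizer of a block meeting $T_t$ therefore has bounded index in $F$, and Lemma~\ref{lem:trans} shows that this block contains $T_t$. This is impossible, since $u\le n/2<N$ for $m$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The tracks meeting $S$ and their images under $F$ form a set of at most $3(m+2C)$ tracks, each of which has at most $2C+1$ images. Let $E_0$ be the kernel of the action of $F$ on this set, so that $[F:E_0]\le e^{O(m)}$. The image of $E_0$ in $P_t$ is normal, and it is non-trivial by Lemma~\ref{lem:size}. By Lemma~\ref{lem:alt} it contains $\Alt(\Omega_t)$.

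Let $E\le E_0$ be the subgroup of elements that act by an even permutation on each of the $3m$ sets $\Omega_t$. We still have $[F:E]\le e^{O(m)}$. Since $E$ contains the derived group of $E_0$, it maps onto each $\Alt(\Omega_t)$.

Let $t\ne t'$. The image of $E$ in $\Alt(\Omega_t)\times\Alt(\Omega_{t'})$ has order at least $(N!)^2e^{-O(N)}$ by Lemma~\ref{lem:size}. For $m$ large this exceeds $|\Omega_t|!$, by (\ref{eq:omega}). A subgroup of a product of two simple groups that maps onto both is either the whole product or the graph of an isomorphism. Hence $E$ maps onto $\Alt(\Omega_t)\times\Alt(\Omega_{t'})$.

Fix $t$. For each $t'\neq t$, the kernel of the action of $E$ on $\Omega_{t'}$ maps onto $\Alt(\Omega_t)$. As $\Alt(\Omega_t)$ is perfect, so does the iterated commutator of these kernels, and that subgroup acts trivially on every $\Omega_{t'}$ with $t'\ne t$. Therefore $E$ maps onto $\prod_t\Alt(\Omega_t)$, whose order is at least $(N!/2)^{3m}$.
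\end{proof}

\section{Groups quasi-isometric to the example}

Throughout this section $H$ is a compactly generated locally compact group, with the word metric of a compact generating set. We fix a quasi-isometry $\Phi\colon H\to X$ and a quasi-inverse $\bar\Phi$.

\subsection{An open subgroup acting locally}

For $h\in H$ put $\varphi_h(\xi)=\Phi(h\,\bar\Phi(\xi))$. These maps are $K$-quasi-isometries of $X$ for a common $K$, and $\varphi_{gh}$ is uniformly close to $\varphi_g\varphi_h$. Moreover every vertex is uniformly close to some $\varphi_h(c_*,0)$. Theorem~\ref{theo:rigid} and the remark following its proof provide actions of $H$ on $\Con$ and on $\Lab$, which we write as $hc$ and $h\ell$. They also provide uniform quasi-isometries $\beta_h$ of $\ZZ^3$.

\begin{lem}\label{lem:flux}
There are a finite index subgroup $H_0\le H$ and a homomorphism $f\colon H_0\to\ZZ^3$ such that $|\beta_hx-x-f(h)|$ is bounded independently of $h\in H_0$ and $x\in\ZZ^3$. The group $H_0$ contains every $h$ for which $\beta_h$ is at finite distance from the identity.
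\end{lem}

\begin{proof}
Two tracks are parallel if and only if their Hausdorff distance is finite. By Theorem~\ref{theo:rigid}(iv), the group $H$ permutes the three families of parallel tracks. Each family is a copy of $\ZZ$, and the induced bijections between families are uniform quasi-isometries. Let $H_0$ be the subgroup preserving each family and each of its two ends. It has finite index and satisfies the last assertion.

Let $\theta$ be the bijection of $\ZZ$ induced by $h\in H_0$ on one family, and let $I_j=\{i\in\ZZ\mid i\le j\}$. Suppose that $i\le j$ and $\theta(i)>\theta(j)$. The sequence $\theta(i),\theta(i-1),\dots$ tends to $-\infty$ in bounded steps, so it passes close to $\theta(j)$, and this bounds $j-i$. The case $i>j$ and $\theta(i)<\theta(j)$ is symmetric. Thus $\theta(I_j)$ and $I_{\theta(j)}$ differ in a uniformly bounded number of points. The integer
$$v(h)=|\theta(I_j)\setminus I_j|-|I_j\setminus\theta(I_j)|$$
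does not depend on $j$, because $\theta$ is a bijection. It is additive in $h$, and it is uniformly close to $\theta(j)-j$. Let $f$ have as its coordinates the three homomorphisms $v$ so obtained. The required estimate follows from Theorem~\ref{theo:rigid}(iv), applied to the three tracks through $x$.
\end{proof}

\begin{prop}\label{prop:L}
The subgroup $L=\ker f$ has the following properties.
\begin{enumerate}[(i)]
\item There is an integer $C$ such that the action of $L$ is $C$-local and
$$\Delta(hc,hc')\subset\Delta(c,c')^{+C}\qquad\text{for all }h\in L\text{ and }c,c'\in\Con.$$
\item The stabilizer in $L$ of any configuration is a compact open subgroup of $H$.
\item $L$ has finitely many orbits on $\Con$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For $h\in L$ the map $\beta_h$ is uniformly close to the identity, so this is Theorem~\ref{theo:rigid}.

\medskip\noindent
(ii) Let $U_c$ be the stabilizer of $c$ in $L$, and let $Z=\bar\Phi(\{c\}\times\ZZ^3)$. For $h\in U_c$, the map $\varphi_h$ moves the points of the leaf of $c$ by a uniformly bounded distance. Hence there is a compact ball $Q\subset H$ such that every $h\in U_c$ satisfies
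\begin{equation}\label{eq:closed}
z\inv h^kz\in Q\qquad\text{for all }z\in Z\text{ and }k\in\ZZ .
\end{equation}
Conversely, if $h$ satisfies (\ref{eq:closed}), then $hc=c$ and the maps $\beta_{h^k}$ are uniformly close to the identity. By Lemma~\ref{lem:flux} we get $h\in H_0$ and $f(h)=0$. So $U_c$ is defined by (\ref{eq:closed}), which shows that it is compact. Its index in $H$ is countable, so it is open by Baire's theorem.

\medskip\noindent
(iii) Given $c\in\Con$, choose $h\in H$ with $\varphi_h(c_*,0)$ uniformly close to $(c,0)$. Since $X$ is locally finite, $h\inv c$ lies in a finite set that does not depend on $c$. Write $h=h_0g$, with $h_0\in H_0$ and $g$ in a fixed finite transversal. The point $\beta_h(0)$ is uniformly close both to $0$ and to $\beta_g(0)+f(h_0)$. Hence $f(h_0)$ takes finitely many values, and $h$ lies in a fixed finite union of cosets $Lg'$.
\end{proof}

\subsection{Proof of Theorems~\ref{theo:graph} and~\ref{theo:lattice}}

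By Proposition~\ref{prop:basic}, it remains to prove Theorem~\ref{theo:lattice}. Suppose that $\Gamma$ is a lattice in $H$, of covolume $\kappa$ with respect to a Haar measure $\mu$. Let $L$ and $C$ be as in Proposition~\ref{prop:L}. Choose representatives $c_1=c_*,c_2,\dots,c_\nu$ for the $L$-orbits on $\Con$, and let $U_i$ be the stabilizer of $c_i$ in $L$. The groups $\Gamma\cap U_i$ are finite.

Let $S$ be a cube of large side $m$ containing all the sets $\Delta(c_*,c_i)$. Put $S_1=S^{+C}$ and $S_2=S^{+2C}$, and define
$$\Sigma=\{h\in L\mid hc_*\in\Bx(c_*,S_1)\},\qquad V=\langle\Sigma\rangle,\qquad\mathcal Z=V\cdot\Bx(c_*,S_1).$$
We record three facts about $\mathcal Z$, all consequences of Proposition~\ref{prop:L}(i).

\medskip\noindent
\emph{(a) We have $\mathcal Z\subset\Bx(c_*,S_2)$.} For $g\in L$ and $h\in\Sigma$ we have $\Delta(gc_*,ghc_*)\subset S_2$. Hence right multiplication by an element of $\Sigma$ or of $\Sigma\inv$ does not change the box over $S_2$ that contains $gc_*$. It follows that $Vc_*\subset\Bx(c_*,S_2)$. Moreover $\Delta(gc,gc_*)\subset S_2$ for all $g\in V$ and $c\in\Bx(c_*,S_1)$.

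\medskip\noindent
\emph{(b) We have $\mathcal Z=\bigcup_iVc_i$, and $U_i\le V$ for each $i$.} Suppose that $h\in L$ and $hc_i\in\Bx(c_*,S_1)$. Since $\Delta(hc_*,hc_i)\subset S_1$, we get $h\in\Sigma$. Both assertions follow.

\medskip\noindent
\emph{(c) The set $\mathcal Z$ is a union of boxes over $S$.} Let $g\in V$ and $c\in\Bx(c_*,S_1)$. If $\Delta(gc,c')\subset S$, then $\Delta(c,g\inv c')\subset S_1$, so that $c'\in\mathcal Z$.

\medskip
By (a) and (b), the group $V$ contains $U_1$ with finite index. It is thus compact and open, and $F=\Gamma\cap V$ is finite. Since $V/F$ embeds as an open subset of $H/\Gamma$, we have $\mu(V)\le\kappa|F|$. By (b), there is an index $i$ with $|Vc_i|\ge|\mathcal Z|/\nu$. For this index,
$$|Fc_i|=\frac{|F|}{|\Gamma\cap U_i|}\ge\frac{\mu(U_i)\,|Vc_i|}{\kappa\,|\Gamma\cap U_i|}\ge\delta\,|\mathcal Z|,\qquad\text{where }\ \delta=\min_j\frac{\mu(U_j)}{\nu\kappa\,|\Gamma\cap U_j|}.$$
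The constant $\delta$ does not depend on $m$. By (c), the orbit $Fc_i$ contains a proportion at least $\delta$ of some box $\Bx(c,S)\subset\mathcal Z$. By (a), it is contained in $\Bx(c_*,S_2)=\Bx(c,S^{+2C})$.

We may therefore apply Proposition~\ref{prop:finite}, with the constant $2C$. For $m$ large it gives, in view of (\ref{eq:box}),
$$|F|\ge\big((2m^2)!/2\big)^{3m}=2^{3m^3-3m}\,b(m).$$
On the other hand, (a) yields
$$|F|=|\Gamma\cap U_i|\cdot|Fc_i|\le\max_j|\Gamma\cap U_j|\cdot b(m+4C)\le e^{O(m^2\log m)}\,b(m).$$
The last inequality holds because
$$\frac{b(m+1)}{b(m)}\le\big((2(m+1)^2)!\big)^3\left(\frac{(2(m+1)^2)!}{(2m^2)!}\right)^{3m}= e^{O(m^2\log m)}.$$
The two estimates on $|F|$ contradict each other when $m$ is large. \qed

\begin{rem*}
The argument depends on the presence of large symmetric groups, and it also uses the fact that the labels at a point can only be changed from nearby. We do not know whether a counterexample to Question~\ref{ques:main} can be solvable, or compactly presented, or of subexponential growth.
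\end{rem*}

\end{document}
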